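\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\Ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
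\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\title{Virtually free quotients and the profinite genus of real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe the finitely generated groups that have the same finite quotients as a cubulated
cocompact lattice $\Gamma<\Isom(\HH^n)$, in every dimension $n\geq3$. If $\Delta$ is any finitely
generated residually finite group, then every isomorphism $\wh\Delta\to\wh\Gamma$ is induced, up to
conjugation, by an embedding $\Delta\to\Gamma$. This applies to all cocompact arithmetic lattices of
simplest type, and it holds more generally for cubulated hyperbolic Poincar\'e duality groups of
dimension at least three. It follows that these lattices are profinitely rigid among the lattices of
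$\Isom(\HH^n)$ and satisfy $\Out(\Gamma)\cong\Out(\wh\Gamma)$. Cocompact arithmetic lattices in
dimension four are profinitely rigid among all finitely presented residually finite groups, and
cocompact lattices in dimension three are profinitely rigid in the absolute sense. The proof uses
Poincar\'e duality and twisted cocycles to give $\Delta$ virtually free quotients, and two limits of
actions on trees to place $\Delta$ in a single component of a completed cube complex.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Gamma$ and $\Delta$ be finitely generated residually finite groups with the same finite
quotients. Then $\Delta$ is a second dense subgroup of $\wh\Gamma$, and very little else is known
about it. However geometric $\Gamma$ may be, we are not told that $\Delta$ is finitely presented,
linear or good, or that it acts on any space. In this paper we prove that when $\Gamma$ is a
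cubulated cocompact real hyperbolic lattice of dimension at least three, $\Delta$ is conjugate in
$\wh\Gamma$ to a subgroup of $\Gamma$ (Theorem~\ref{thm:realization}).

Most previous work concerns dimension three. Wilton and Zalesskii showed that finite quotients detect
hyperbolicity among $3$-manifolds \cite{WZ17}, and Liu showed that they determine a finite volume
hyperbolic $3$-manifold up to finitely many possibilities \cite{Liu}. Xu \cite{Xu} and Hou \cite{Hou}
have now proved that lattices in $\PSL_2(\mathbb C)$ are distinguished from one another by their
profinite completions. These theorems assume that the second group is also a lattice or a
$3$-manifold group, and the proofs in \cite{Liu,Hou} depend on fibrations over the circle. Rigidity
among all finitely generated residually finite groups was proved for certain arithmetic Kleinian and
Fuchsian groups by Bridson, McReynolds, Reid and Spitler \cite{BMRS20,BMRS21}. Goel has announced it
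for free and surface groups \cite{Goel}; we do not use that work. Hou proposes completed cube
complexes as a route to higher dimensions. His realization theorem recovers a discrete isomorphism in
any dimension, once both groups act on complexes and the completed complexes have been matched.

Here we remove both the restriction on the dimension and the hypotheses on the second group. A
subgroup $\Delta\leq\Gamma$ whose inclusion induces an isomorphism of profinite completions is a
\emph{Grothendieck subgroup}; in general it can be proper \cite{BG}. Our theorem says that the
profinite genus of $\Gamma$ consists exactly of its finitely generated Grothendieck subgroups. In
dimension three there are no proper ones. For arithmetic lattices in dimension four we show that
there are no finitely presented proper ones (Theorem~\ref{thm:four}). We do not claim that
$\Delta=\Gamma$ in general, and we do not treat lattices with cusps or lattices that are not
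cubulated.

The first task is to make $\Delta$ act on trees. A finite index subgroup $U\leq\Gamma$ splits along
its hyperplanes, and so maps onto the free fundamental group $F$ of a finite graph. Let $\Lambda$ be
the image of $\Delta\cap\wh U$ in $\wh F$. A cohomology class that comes from $\Lambda$ cannot change
the growth of spaces of twisted cocycles along the finite quotients of $F$. By Poincar\'e duality in
dimension at least three, a class that is nonzero on a vertex group does change it. Comparing the two
facts gives $\wh\Lambda=\wh F$, and the same conclusion follows for every quotient of $F$. Applying
this to a rigid triangle group, we find that $\Lambda$ is free (Theorem~\ref{thm:free}).

The resulting actions of $\Delta\cap\wh U$ on trees need not be uniformly acylindrical, so we pass to
the limit in two stages. We first fill a hyperplane group to a fixed finite group, in the manner of
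the divisible fillings of \cite{Hou}, and let the vertex groups grow. The Rips machine
\cite{Sela,Guirardel} and trees of cylinders \cite{GL} then give an action whose acylindricity
constants are independent of the filling. Next we let the filling grow. If the actions diverged,
$\wh U$ would split over an abelian subgroup, which it does not. So $\Delta\cap\wh U$ preserves a path
component of each profinite hyperplane tree (Theorem~\ref{thm:tree}). A Helly argument in the
completion of a right-angled Artin group turns these components into a single conjugator.

The theorems are stated in Section~\ref{sec:main}, and Section~\ref{sec:prelim} recalls the profinite
background. Sections~\ref{sec:cocycles} and~\ref{sec:free} construct the free quotients,
Section~\ref{sec:trees} takes the two limits, and Section~\ref{sec:realization} proves the
realization theorem. Lattices are treated in Section~\ref{sec:lattices}.

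\subsection*{Definitions and notations}
Homomorphisms of profinite groups are continuous, and a bar denotes closure. A group is
\emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex, and \emph{special} if
it is the fundamental group of a compact special cube complex. It is \emph{good} if it has the same
cohomology as its profinite completion for all finite coefficient modules. Groups act on simplicial
trees without inversions, and splittings are nontrivial. We write $Z^1$ for the space of
$1$-cocycles. Tensor products are taken over the coefficient field and carry the diagonal action.

\begin{definition}
A \emph{discrete form} of a profinite group $G$ is a finitely generated subgroup $\Delta\leq G$ whose
inclusion induces an isomorphism $\wh\Delta\to G$.
\end{definition}

If $G'\leq G$ is open, then $\Delta\cap G'$ is a discrete form of $G'$. For a finite $G$-module $M$,
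restriction identifies $Z^1(\Delta,M)$ with the space of continuous cocycles on $G$, so this space is
the same for all discrete forms.

\begin{definition}
An \emph{admissible pair} $(U,T)$ consists of a special hyperbolic group $U$ that is an orientable
Poincar\'e duality group of dimension $n\geq3$, and a cocompact action of $U$ on a tree $T$. We
require that edge stabilizers be quasiconvex and that the stabilizers of distinct edges intersect
trivially. If $N$ is the subgroup generated by the vertex stabilizers, the free group
\[
F=U/N=\pi_1(U\backslash T)
\]
is the \emph{graph quotient} of the pair. We set $\wh T=\varprojlim U'\backslash T$, where $U'$ runs
over the finite index normal subgroups of $U$.
\end{definition}

The vertex stabilizers of an admissible pair are also quasiconvex. The pair stays admissible if we
pass to a finite index subgroup of $U$ or collapse some orbits of edges.

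\section{Main theorems}\label{sec:main}
We state the two results about a single tree first. They lead to the realization theorem, which is
the main result, and then to the applications.

\begin{theorem}\label{thm:free}
Let $(U,T)$ be an admissible pair with graph quotient $F$, and let $\Delta$ be a discrete form of
$\wh U$. The image of $\Delta$ in $\wh F$ is a free group and a discrete form of $\wh F$.
\end{theorem}

\begin{theorem}\label{thm:tree}
Let $(U,T)$ be an admissible pair with one orbit of edges, and let $\Delta$ be a discrete form of
$\wh U$. There is a nonempty $\Delta$-invariant set $\tau$ of vertices of $\wh T$ such that:
\begin{enumerate}
\item any two vertices of $\tau$ are joined by a finite edge path with vertices in $\tau$;
\item every vertex of $\tau$ is fixed by a nontrivial element of $\Delta$;
\item every profinite subtree of $\wh T$ invariant under a nontrivial element of $\Delta$ meets $\tau$.
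\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:realization}
Let $\Gamma$ be a cubulated hyperbolic group with a finite index subgroup that is a Poincar\'e
duality group of dimension $n\geq3$. Let $\Delta$ be any finitely generated residually finite group.
Every isomorphism $\Phi:\wh\Delta\to\wh\Gamma$ can be written
\[
\Phi=\Inn(u)\circ\wh f,\qquad u\in\wh\Gamma,
\]
where $f:\Delta\to\Gamma$ is an injective homomorphism, unique up to conjugation in $\Gamma$.
\end{theorem}

\subsection*{Profinite rigidity for hyperbolic lattices}
A cocompact lattice in $\Isom(\HH^n)$ is known to be cubulated if $n=3$ \cite{BW}, if it is arithmetic
of simplest type \cite{BHW}, or if it is a reflection group \cite{NR}. For even $n$, every arithmetic
lattice is of simplest type.

\begin{theorem}\label{thm:lattices}
Let $\Gamma<\Isom(\HH^n)$, $n\geq3$, be a cubulated cocompact lattice, possibly with torsion. Every
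finitely generated residually finite group $\Delta$ with $\wh\Delta\cong\wh\Gamma$ is isomorphic to a
Grothendieck subgroup of $\Gamma$. Moreover, $\Delta\cong\Gamma$ in each of the following cases:
\begin{enumerate}
\item $\Delta$ is a lattice in $\Isom(\HH^n)$;
\item $\Delta$ is good, or has virtual cohomological dimension at least $n$;
\item $n=3$.
\end{enumerate}
The natural map $\Out(\Gamma)\to\Out(\wh\Gamma)$ is an isomorphism.
\end{theorem}

\begin{theorem}\label{thm:four}
Let $\Gamma<\Isom(\HH^4)$ be a cocompact arithmetic lattice. Every finitely presented residually
finite group with the same finite quotients as $\Gamma$ is isomorphic to $\Gamma$.
\end{theorem}

\section{Profinite preliminaries}\label{sec:prelim}
Cubulated hyperbolic groups are virtually special \cite{Agol}, and virtually special hyperbolic groups
are good \cite[Theorem~9]{KW}. We also use the following results.

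\begin{theorem}[Haglund--Wise, Wilton--Zalesskii, Minasyan]\label{thm:special}
Let $U$ be a special hyperbolic group.
\begin{enumerate}
\item Every quasiconvex subgroup $H$ is special and a virtual retract of $U$. In particular $H$ is
separable and $\cl H=\wh H$ \cite{HW}.
\item The closures of a malnormal family of quasiconvex subgroups form a malnormal family in $\wh U$
\cite[Theorem~3.3]{WZ17}.
\item Finitely generated pro-$p$ subgroups of $\wh U$ are free pro-$p$ \cite[Theorem~F]{WZ17}. Hence
$\wh U$ is torsion-free, and its closed abelian subgroups have cohomological dimension at most one.
\item $U$ is conjugacy separable, $C_{\wh U}(g)=\cl{C_U(g)}$ for $g\in U$, and products of quasiconvex
subgroups are separable \cite{Min06,Min12}.
\end{enumerate}
\end{theorem}

By (i), the splitting given by an admissible pair is efficient. So $\wh T$ is the standard profinite
tree of the completed splitting, and the stabilizer in $\wh U$ of a cell of $T$ is the closure of its
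stabilizer in $U$ \cite[Section~6.5]{Ribes}. A \emph{subtree} of a profinite tree is a nonempty closed
connected subgraph.

\begin{theorem}[{\cite[Sections~2.4 and~4.1]{Ribes}}]\label{thm:ribes}
Let a profinite group $G$ act on a profinite tree.
\begin{enumerate}
\item A nonempty intersection of subtrees is a subtree. In particular, a subtree containing the ends
of a finite reduced edge path contains the path.
\item The fixed set of $G$ is empty or a subtree. It is nonempty if $G$ is finite.
\item Every invariant subtree contains a minimal one. A minimal invariant subtree with more than one
vertex is the only minimal invariant subtree.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:helly}
Finitely many pairwise intersecting subtrees of a profinite tree have a common vertex.
\end{lemma}
\begin{proof}
For three subtrees, $\sigma_3\cap(\sigma_1\cup\sigma_2)$ is connected. So its nonempty closed
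subgraphs $\sigma_3\cap\sigma_1$ and $\sigma_3\cap\sigma_2$ meet. In general, replace
$\sigma_1,\sigma_2$ by their intersection and use induction.
\end{proof}

The next two lemmas adapt arguments from \cite[Sections~3 and~4]{Hou}.

\begin{lemma}\label{lem:acyl}
Let $(U,T)$ be admissible and $1\neq g\in\wh U$. The fixed set of $g$ in $\wh T$ is empty, a vertex, or
a single edge with its endpoints.
\end{lemma}
\begin{proof}
Representatives of the edge stabilizers form a malnormal family, so $g$ fixes at most one edge by
Theorem~\ref{thm:special}(ii). A nonempty fixed set is connected.
\end{proof}

\begin{lemma}\label{lem:conjugator}
Let $\Gamma$ be hyperbolic and virtually special, and let $x\in\wh\Gamma$. If
$\Gamma\cap x^{-1}\Gamma x$ is not virtually cyclic, then $x\in\Gamma$.
\end{lemma}
\begin{proof}
Let $U$ be a special normal subgroup of finite index. We may multiply $x$ on the left by elements of
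$\Gamma$, so assume $x\in\wh U$. The group $U\cap x^{-1}Ux$ contains two noncommuting elements. Their
centralizers $A,B$ in $U$ are distinct maximal cyclic subgroups, so $\cl A\cap\cl B=1$ by
Theorem~\ref{thm:special}(ii). Part (iv) gives $x\in U\cl A\cap U\cl B$. We may thus assume that
$x\in\cl A$ and $x=gy$ with $g\in U$, $y\in\cl B$. Then $g\in U\cap\cl A\,\cl B=AB$. Writing $g=ab$, we
obtain $a^{-1}x=by\in\cl A\cap\cl B=1$.
\end{proof}

\section{Twisted cocycles}\label{sec:cocycles}
In this section $k=\F_p$. For a homomorphism $\xi$ from a group to $k$, let $M_\xi$ be the module $k^2$
on which $g$ acts by $\left(\begin{smallmatrix}1&\xi(g)\\0&1\end{smallmatrix}\right)$. We estimate the
effect of tensoring with $M_\xi$ in two ways.

\subsection*{The obstruction from duality}
Let $(U,T)$ be admissible, with graph quotient $F=U/N$. For a finite quotient $R$ of $U$, write $k^R$
for the module of functions on $R$. It contains $k$ as the constants.

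\begin{lemma}\label{lem:transfer}
Every class in $H_1(N,k)$ maps to zero in $H_1(N,k^R)$ for some finite quotient $R$ of $U$.
\end{lemma}
\begin{proof}
Let $\mathcal C=\varinjlim k^R$ be the module of locally constant functions on $\wh U$. Homology
commutes with direct limits, so it suffices to prove $H_1(N,\mathcal C)=0$. Shapiro's lemma and
Poincar\'e duality give
\[
H_1(N,\mathcal C)\cong H_1(U,\mathcal C\otimes k[F])\cong H^{n-1}(U,\mathcal C\otimes k[F]).
\]
Let $H$ be a vertex or edge stabilizer. It is good and of type $FP$, and it acts trivially on $k[F]$.
So $H^j(H,\mathcal C\otimes k[F])$ is a direct sum of copies of $H^j(\wh H,\mathcal C)$. Since $\wh H$
embeds in $\wh U$, the $\wh H$-module $\mathcal C$ is coinduced from the trivial subgroup, and these
groups vanish for $j\geq1$. As $n\geq3$, this covers $j=n-1$ and $j=n-2$. The Mayer--Vietoris sequence
of the graph of groups finishes the proof.
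\end{proof}

\begin{proposition}\label{prop:drop}
Suppose that $F\neq1$ and that $\xi\in\Hom(U,k)$ is nonzero on $N$. There are a finite index subgroup
$U'\leq U$ and a finite $k[U']$-module $V$ such that, for every finite $k[F]$-module $L$,
\begin{equation}\label{eq:drop}
\dim Z^1(U',M_\xi\otimes V\otimes L)\leq2\dim Z^1(U',V\otimes L)-\dim L.
\end{equation}
\end{proposition}
\begin{proof}
\step1 The locally finite tree $N\backslash T$ is the universal cover of $U\backslash T$, and $N$ is
the fundamental group of a tree of groups over it. For a finite subtree $K$ containing a fixed base
vertex, let $N_K\leq N$ be the fundamental group of the part over $K$. The group $N$ is the directed
union of the $N_K$.

Choose $\eta\in H_1(N,k)$ with $\xi(\eta)\neq0$, and choose $R$ by Lemma~\ref{lem:transfer}. For large
$K$, the class $\eta$ comes from a class in $H_1(N_K,k)$ that dies in $H_1(N_K,k^R)$. Fix such a $K$
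and put $B=N_K$. The augmentation $k[R]\to k$ is the transpose of $k\to k^R$, so
\begin{equation}\label{eq:nolift}
\xi|_B\ \text{is not in the image of}\ H^1(B,k[R])\longrightarrow H^1(B,k).
\end{equation}

\step2 Let $K'$ be the union of $K$ and all closed edges meeting it. Since $F$ is residually finite,
there is a finite index subgroup $U'\geq N$ such that $K'$ embeds in $U'\backslash T$. This graph is
not a tree, so it has edges outside $K'$. None of them meets $K$. Let $Z$ be the compact set of edges
of $\wh T$ lying over the edges outside $K'$.

Collapsing the edges over $K$ gives an admissible pair for $U'$. In its profinite tree, $\cl B$ fixes a
vertex that is incident to no edge of $Z$. By Lemma~\ref{lem:acyl}, $\cl B$ acts freely on $Z$. For open
normal subgroups $O\leq\wh{U'}$, the compact sets
\[
\{(b,z)\in\cl B\times Z: bz\in Oz,\ b\text{ has nontrivial image in }R\}
\]
are directed and have empty intersection, so one of them is empty. For that $O$, set $Y=O\backslash Z$.
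This is a nonempty finite $U'$-set whose $B$-stabilizers map trivially to $R$. Hence there is a
$B$-equivariant map $Y\to R$. By \eqref{eq:nolift}, $\xi|_B$ does not lift to $H^1(B,k[Y])$.

\step3 Define $V$ by the exact sequence $0\to V\to k[Y]\to k\to0$, and let $a\in H^1(U',V)$ be the
class of this extension. Up to sign, the connecting homomorphism is the cup product with $a$. Step~2
therefore gives
\[
(\xi\smile a)|_B\neq0\quad\text{in }H^2(B,V).
\]
The class $a$ vanishes on every subgroup that fixes a point of $Y$. In particular it vanishes on the
groups of the edges outside $K'$.

Now collapse $K'$. In the resulting graph of groups for $U'$, the group $N_{K'}$ is a vertex group,
and it acts trivially on $L$. For $l\in L$, take the class $a\otimes l$ on $N_{K'}$ and zero on the
other vertex groups. All these classes vanish on the edge groups. By Mayer--Vietoris, they are the
restrictions of a class in $H^1(U',V\otimes L)$. Restricting cup products to $B$, we see that
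\[
Z^1(U',V\otimes L)\longrightarrow H^2(U',V\otimes L),\qquad z\longmapsto\xi\smile[z],
\]
has rank at least $\dim L$. This is the last map in the exact sequence
\[
0\to Z^1(U',V\otimes L)\to Z^1(U',M_\xi\otimes V\otimes L)\to Z^1(U',V\otimes L)\to H^2(U',V\otimes L),
\]
and \eqref{eq:drop} follows.
\end{proof}

\subsection*{Invariance under twisting}
Let $\Lambda$ be a finitely generated group with a descending chain of normal subgroups of trivial
intersection, whose quotients $\Lambda_c$ are torsion-free nilpotent. Then $\Lambda$ is bi-orderable,
and $k[\Lambda]$ embeds in the Malcev--Neumann division ring $\mathcal D$ of series with well-ordered
support. For a finite matrix $J$ over $k[\Lambda]$, let $\rk J$ be its rank over $\mathcal D$. Let
$\rk_cJ$ be its rank over the Ore division ring of $k[\Lambda_c]$.

\begin{theorem}[Jaikin-Zapirain]\label{thm:jaikin}
We have $\rk_cJ\leq\rk J$ for all $c$, with equality for all large $c$.
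\end{theorem}

This is \cite[Theorem~1.2 and Corollary~1.3]{JZ21}, since the division closure of $k[\Lambda]$ in
$\mathcal D$ is its Hughes-free division ring of fractions. The statement extends to matrices with
finitely many columns and infinitely many rows, whose rank is the largest rank of a finite submatrix.
The next lemma is a version of the twisting invariance of $\ell^2$-Betti numbers; compare \cite{KS}.

\begin{lemma}\label{lem:twist}
Let $\pi:D\to P$ be a homomorphism from a finitely generated group to a finitely generated free
pro-$\ell$ group. Let $V$ and $M$ be finite $k[D]$-modules, and suppose $\ker\pi$ acts trivially on
$M$. Then $P$ has a finite quotient $Q$ with
\[
\bigl|\dim Z^1(D,M\otimes V\otimes k[Q])-\dim M\cdot\dim Z^1(D,V\otimes k[Q])\bigr|<|Q|.
\]
\end{lemma}
\begin{proof}
Let $\Lambda=\pi(D)$, and let $\Lambda_c$ be its image in the torsion-free nilpotent group
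$P/\gamma_c(P)$. Take a presentation of $D$ with $d$ generators and possibly infinitely many relators.
Apply $g\mapsto V(g)\pi(g)$ to its Fox matrix, where $V(g)$ is the matrix of $g$ on $V$. We obtain a
matrix $J_V$ over $k[\Lambda]$ with $d\dim V$ columns, and $Z^1(D,V\otimes k[Q])$ is its space of
solutions in $k[Q]$.

The ring $k[\Lambda_c]$ is Noetherian, so over it finitely many rows generate all the others. Let $Q$
run through a cofinal sequence of finite quotients of $P/\gamma_c(P)$. The module $k[Q]$ is free over
the group ring of the image of $\Lambda_c$. Normalized ranks in a residual chain of finite quotients
of $\Lambda_c$ converge to the Ore rank, in every characteristic \cite[Theorem~0.2]{LLS}. So for large
$c$, Theorem~\ref{thm:jaikin} gives
\[
\lim_Q\frac{\dim Z^1(D,V\otimes k[Q])}{|Q|}=d\dim V-\rk J_V,
\]
and likewise for $M\otimes V$.

It remains to see that $\rk J_{M\otimes V}=\dim M\cdot\rk J_V$. The formula
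$\sum a_\lambda\lambda\mapsto\sum a_\lambda M(\lambda)\lambda$ defines a unital ring homomorphism from
$\mathcal D$ to the ring of square matrices of size $\dim M$ over $\mathcal D$. It carries $J_V$ to
$J_{M\otimes V}$. Every finite matrix over $\mathcal D$ is equivalent to a diagonal matrix of ones and
zeros, so this homomorphism multiplies ranks by $\dim M$.
\end{proof}

\section{Free quotients}\label{sec:free}
Let $(U,T)$ be admissible, with graph quotient $F=U/N$ of rank $r$. Let $\Delta$ be a discrete form of
$\wh U$, and let $\Lambda$ be its image in $\wh F$. We use the following consequence of the Lang--Weil
estimates. If a scheme of finite type over $\F_\ell$ has at most $q^d$ points over each finite
extension $\F_q$, then it has dimension at most $d$, and at most one geometric component of dimension
$d$. Its application to representation varieties follows Jaikin-Zapirain \cite{JZ23}.

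\begin{proposition}\label{prop:form}
The group $\Lambda$ is a discrete form of $\wh F$. For every prime $\ell$, it embeds in the pro-$\ell$
completion $F_\ell$ of $F$.
\end{proposition}
\begin{proof}
Assume $F\neq1$. For a finite index normal subgroup $F'\leq F$, let $P(F')$ be the quotient of $\wh F$
by the kernel of $\wh{F'}\to F'_\ell$. Let $\Lambda(F')$ be the image of $\Delta$ in $P(F')$. It maps
onto $\Lambda(F)\leq F_\ell$.

\step1 A homomorphism from $\Lambda(F')$ to a finite group determines a homomorphism $\theta$ on
$\wh\Delta=\wh U$. We claim that $\theta(N)=1$. Replacing $U$ by the preimage of $F'$, we may assume
$F'=F$.

Suppose the image under $\theta$ of some vertex stabilizer contains a subgroup $C$ of prime order $p$.
Put $U_1=U\cap\theta^{-1}(C)$, and let $\xi:\wh{U_1}\to C\cong\F_p$ be the restriction of $\theta$. Then
$\xi$ is nonzero on a vertex stabilizer of $U_1$. The graph quotient of $(U_1,T)$ maps onto a finite
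index subgroup of $F$, so it is nontrivial. Proposition~\ref{prop:drop} gives $U'\leq U_1$ and $V$
satisfying \eqref{eq:drop} with $L=\F_p[Q]$, for every finite quotient $Q$ of $F_\ell$. The same
inequality holds for the discrete form $D=\Delta\cap\wh{U'}$. But $\xi|_D$ factors through the image of
$D$ in $F_\ell$. This contradicts Lemma~\ref{lem:twist}.

\step2 Given $F'$, choose $\rho:F\to\SL_m(\F_\ell)$ with kernel $F'$. Consider the affine
$\F_\ell$-scheme $X'=\Hom(\Lambda(F'),\SL_m)$ and its closed subscheme $X=\Hom(\Lambda(F),\SL_m)$. Put
$d=r(m^2-1)$. By Step~1,
\[
|X'(\F_q)|\leq|\Hom(F,\SL_m(\F_q))|\leq q^d.
\]
So $X'$ has dimension at most $d$, and at most one geometric component of that dimension.

A lift of $\rho$ to a finite local $\F_\ell$-algebra maps $F'$ into an $\ell$-group, and so factors
through $P(F')$. Together with Step~1, this shows that $\rho$ has the same lifts as a representation of
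$F$ and as a representation of $\Lambda(F')$. Hence $X'$ is smooth of dimension $d$ at $\rho$. For the
same reason, $X$ is smooth of dimension $d$ at the trivial representation. The unique component of
dimension $d$ therefore lies in $X$ and contains $\rho$. Thus $\Delta\to F/F'$ factors through
$\Lambda(F)$.

Since $F'$ was arbitrary, $\Lambda\to\Lambda(F)$ is injective. Step~1 now says that every homomorphism
from $\Lambda$ to a finite group extends to $\wh F$.
\end{proof}

\begin{lemma}\label{lem:quotients}
For every normal subgroup $R\leq F$, the image of $\Lambda$ in $\wh{F/R}$ is a discrete form.
\end{lemma}
\begin{proof}
By right exactness of completion, we must show that $\Lambda\cap\cl R$ is dense in $\cl R$. Let
$1\neq w\in R$. By Marshall Hall's theorem, $w$ lies in a finite index subgroup $F'$ such that it is
freely homotopic to an embedded circuit in the corresponding cover of $U\backslash T$. Let $U'$ be the
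preimage of $F'$, and collapse the edges of $T$ over this circuit. We obtain an admissible pair whose
graph quotient is $F'/\Ncl w$, the normal closure being taken in $F'$.

Let $K$ be the kernel of $\wh{U'}\to\wh{F'/\Ncl w}$. By Proposition~\ref{prop:form} for this pair,
$\Delta\cap K$ is dense in $K$. The image of $K$ in $\wh F$ contains $w$ and lies in $\cl R$. Hence $w$
is in the closure of $\Lambda\cap\cl R$.
\end{proof}

Let $\Omega=\langle t_1,t_2\mid t_1^2,t_2^3,(t_1t_2)^8\rangle$ be the $(2,3,8)$ triangle group. We
combine the following published results.

\begin{theorem}\label{thm:triangle}
\begin{enumerate}
\item Every discrete form of $\wh\Omega$ is isomorphic to $\Omega$ \cite{BMRS21}.
\item For every sufficiently large $m$ there is $e\geq1$ such that $\Omega$ maps onto
$\PSL_m(\F_{\ell^{ej}})$ for all large primes $\ell$ and all $j\geq1$ \cite{LLM}.
\item The probability that two elements generate $\PSL_m(\F_q)$ tends to one as $q\to\infty$ \cite{KL}.
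\item A finitely generated residually free group in which centralizers of nontrivial elements are
abelian is a limit group \cite{Baumslag}. A limit group with free profinite completion is free
\cite{Wilton}.
\end{enumerate}
\end{theorem}

The passage through limit groups below is similar to the one in \cite{JZL}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Proposition~\ref{prop:form}, only freeness remains. It is clear if $r\leq1$. Since $\Lambda$ is
torsion-free, it suffices by Stallings' theorem to show that it is virtually free. We may therefore
pass to a finite index subgroup and assume $r\geq4$. Let $a_1,\ldots,a_r$ be a basis of $F$.

Let $1\neq x\in\Lambda$. We claim that $\wh\phi(x)\neq1$ for some epimorphism $\phi:F\to\Omega$. Embed
a finite quotient of $\Lambda$ in which $x$ survives in a large alternating group $\mathrm{Alt}(m)$.
Choose $\ell$ and $e$ for this $m$ by Theorem~\ref{thm:triangle}(ii). Because $\wh\Lambda=\wh F$, the
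$\F_\ell$-scheme $X=\Hom(\Lambda,\SL_m)$ has the same points as $\SL_m^r$ over every finite
$\F_\ell$-algebra. So it is smooth of pure dimension $d=r(m^2-1)$, and it is geometrically irreducible
by Lang--Weil. The permutation matrices show that the locus where $x$ is scalar is a proper closed
subset. It therefore has $O(q^{d-1})$ points over $\F_q$.

Take $q=\ell^{ej}$ large. By Theorem~\ref{thm:triangle}(iii), there is $\rho:F\to\PSL_m(\F_q)$ such
that $\wh\rho(x)\neq1$ and $\rho(a_3),\rho(a_4)$ generate the target. Let $s:\Omega\to\PSL_m(\F_q)$ be
onto. Multiply $a_1$ and $a_2$ by suitable words in $a_3,a_4$, so that in the new basis
$\rho(a_i)=s(t_i)$ for $i=1,2$. Define $\phi(a_i)=t_i$ for $i=1,2$, and let $\phi(a_i)$ be any lift of
$\rho(a_i)$ for $i\geq3$. Then $\phi$ is onto and $s\phi=\rho$, which proves the claim.

By Lemma~\ref{lem:quotients} and Theorem~\ref{thm:triangle}(i), $\wh\phi(\Lambda)\cong\Omega$. So
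$\Lambda$ is residually $\Omega$. The group $\Omega$ has an orientable surface subgroup of some finite
index $b$, and this subgroup is residually free. Hence the intersection $\Lambda'$ of all subgroups of
index at most $b$ in $\Lambda$ is residually free. It embeds in $F_\ell$, where centralizers of
nontrivial elements are abelian. Its profinite completion is open in $\wh F$, hence free. By
Theorem~\ref{thm:triangle}(iv), $\Lambda'$ is free.
\end{proof}

\section{Trees by finite fillings}\label{sec:trees}
Let $(U,T)$ be admissible with one orbit of edges, let $W$ be an edge stabilizer, and let $\Delta$ be a
discrete form of $\wh U$. For a finite index normal subgroup $U'\leq U$, let $Q(U')$ be the quotient of
$U$ by the subgroup generated by the vertex stabilizers of $U'$. It is the fundamental group of a graph
of finite groups with edge group $W/(W\cap U')$. Its profinite tree has finite stabilizers and maps
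equivariantly onto $U'\backslash T$.

\begin{lemma}\label{lem:level}
The image of $\Delta$ in $\wh{Q(U')}$ acts on a tree with finite vertex stabilizers and with edge
stabilizers of order at most $[W:W\cap U']$.
\end{lemma}
\begin{proof}
The image is virtually free, by Theorem~\ref{thm:free} for $(U',T)$. Take the Bass--Serre tree of a
reduced decomposition as a graph of finite groups. Suppose an edge $[x,y]$ has a stabilizer of larger
order. By Theorem~\ref{thm:ribes}(ii), this stabilizer fixes exactly one vertex $z$ of the profinite
tree of $Q(U')$. The finite groups $\Stab(x)$ and $\Stab(y)$ contain it, so each has fixed set $\{z\}$.
If $x,y$ lie in different orbits, these two groups generate an infinite group, because the
decomposition is reduced. If $y=tx$, then $t$ has infinite order and $tz=z$. Both cases contradict the
finiteness of $\Stab(z)$.
\end{proof}

\begin{lemma}\label{lem:filling}
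There is a descending cofinal sequence $(W_i)$ of finite index normal subgroups of $W$ with the
following property. The group $J_i=W/W_i$ embeds in $G_i=\wh{U/\Ncl{W_i}}$, and every nontrivial finite
subgroup of $G_i$ fixes exactly one point of $G_i/J_i$.
\end{lemma}
\begin{proof}
The subgroup $W$ is malnormal and quasiconvex. By the malnormal special quotient theorem
\cite{Wise,AGM}, $U/\Ncl{W_i}$ is hyperbolic and virtually special once $W_i$ is deep enough. It is
then good. For deep $W_i$, the group $J_i$ embeds, and the pairs $(U/\Ncl{W_i},J_i)$ and $(U,W)$ have
the same relative cohomology for all modules over the quotient \cite[Algebraic Excision]{PS}. Write
$G=G_i$ and $J=J_i$. For $j\geq n+2$, it follows that restriction $H^j(G,M)\to H^j(J,M)$ is an
isomorphism for finite $G$-modules $M$, and hence for their direct limits.

We now use an argument of Serre; compare \cite{BZ}. Write $\mathcal C(Y)$ for the locally constant
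$\F_p$-valued functions on $Y$, and let $C\leq G$ have prime order $p$. Then
\[
\F_p\cong H^j(G,\mathcal C(G/C))\cong H^j(J,\mathcal C(G/C))\cong H^j(C,\mathcal C(G/J))
\cong\mathcal C\bigl((G/J)^C\bigr).
\]
The first isomorphism is Shapiro's lemma. For the third, both sides equal
$H^j(J\times C,\mathcal C(G))$. For the last, the functions vanishing on the fixed set form a direct
limit of free $\F_p[C]$-modules. So $C$ has exactly one fixed point. A nontrivial torsion element
commutes with its powers of prime order, so it also has exactly one.

Let $H\neq1$ be finite. Summing over the points with nontrivial $H$-stabilizer gives
$\sum_x(|H_x|-1)=|H|-1$. An orbit $\mathcal O$ of such points contributes
$|H|-|\mathcal O|\geq|H|/2$. So there is one orbit, and it is a single point.
\end{proof}

Thus in every subgroup of $G_i$, finite subgroups have bounded order, nontrivial finite subgroups have
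finite normalizers, and distinct maximal finite subgroups intersect trivially. By cofinality,
$\wh U=\varprojlim G_i$.

\begin{lemma}\label{lem:nosplit}
The group $\Delta$ does not split over an abelian subgroup, including the trivial one.
\end{lemma}
\begin{proof}
Suppose $\Delta$ is an amalgam or an HNN extension over an abelian group $H$. Then $\wh U=\wh\Delta$ is
the profinite fundamental group of the graph of closures. It acts on a profinite tree with edge
stabilizers conjugate to $\cl H$ \cite[Section~6.5]{Ribes}. By Theorem~\ref{thm:special}(iii), these
have cohomological dimension at most $1\leq n-2$. Under this condition the completion of a good
Poincar\'e duality group of dimension $n$ fixes a vertex \cite[Corollary~1.11]{WZ19}.

So the splitting is an amalgam $\Delta_1*_H\Delta_2$ with, say, $\cl{\Delta_1}=\wh U$ and
$\cl{\Delta_2}=\cl H$. Then $\Delta_2$ is abelian, and $\Delta/\Ncl{\Delta_1}=\Delta_2/H$ is a
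nontrivial finitely generated abelian group. This contradicts the density of $\Delta_1$.
\end{proof}

\subsection*{Limits of actions}
An arc in an $\mathbb R$-tree is \emph{stable} if all its nondegenerate subarcs have the same
pointwise stabilizer. We use the following case of \cite[Main Theorem]{Guirardel}.

\begin{theorem}[Guirardel]\label{thm:rips}
Let a finitely generated group $D$ act minimally on an $\mathbb R$-tree with no fixed point. Suppose the
stabilizers of tripods and of unstable arcs are finite of bounded order. Then $D$ splits over a finite
subgroup, or the action is a graph of actions. Each vertex action of the latter is simplicial, or is an
action on a line, or is dual, modulo its kernel, to an arational measured foliation on a compact
$2$-orbifold.
\end{theorem}

\begin{definition}
An \emph{approximating sequence} for a group $L$ consists of descending normal subgroups $K_j$ with
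trivial intersection and actions of $L/K_j$ on trees $S_j$. We require constants $\kappa,c$ such that
segments of length $\kappa$ have pointwise stabilizers of order at most $c$ in $L/K_j$.

The words \emph{almost all} refer to a fixed nonprincipal ultrafilter. An element $g\in L$ is
\emph{loxodromic} if it is hyperbolic on almost all $S_j$. In that case, $\E(g)$ is the subgroup of
elements preserving its axis in almost all $S_j$. A group is \emph{elementary} if it has a torsion-free
abelian subgroup of index at most two, outside which every element is an involution.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $L$ have an approximating sequence, and suppose that its nontrivial finite subgroups have finite
normalizers.
\begin{enumerate}
\item Each $\E(g)$ is elementary, and $|\E(g)\cap h\E(g)h^{-1}|\leq2$ for $h\notin\E(g)$.
\item Let $D\leq L$ be finitely generated, with no fixed point in almost all $S_j$. Then one of the
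following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $D$ splits over a finite group or over a subgroup of some $\E(g)$.
\item $D$ acts on a tree with no fixed point, and every finite subset of a vertex or edge stabilizer
fixes a vertex or edge, respectively, in almost all $S_j$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
The action on the axes maps $\E(g)$ to an ultrapower of the infinite dihedral group. The kernel has
order at most $c$ and infinite normalizer, so it is trivial. Thus $\E(g)$ is elementary, and its
elements of infinite order are loxodromic with the same axes as $g$. If $\E(g)\cap h\E(g)h^{-1}$ has
more than two elements, it contains such an element, and then $h$ preserves these axes. This proves
(i). Since commuting loxodromic elements have the same axes, we also have the following fact.
\begin{equation}\label{eq:normalizer}
\parbox{0.85\linewidth}{If $g\neq1$ lies in an abelian subgroup whose nontrivial elements are all
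loxodromic, then the normalizer of that subgroup lies in $\E(g)$.}
\end{equation}

For (ii), fix finitely many generators of $D$. Choose a vertex $x_j\in S_j$ minimizing their largest
displacement $\mu_j$. If $\mu_j$ is bounded for almost all $j$, the ultralimit of $(S_j,x_j)$ is a
simplicial tree satisfying (b). Otherwise, rescale $S_j$ by $1/\mu_j$. The ultralimit is an
$\mathbb R$-tree on which $D$ has no fixed point. Let $S$ be its minimal subtree.

An element fixing an arc $I\subset S$ moves the ends of approximating segments by $o(\mu_j)$. So it
shifts their middle thirds along the segments, by integers of size $o(\mu_j)$. This defines a
homomorphism from $\Stab(I)$ to an ultrapower of $\Z$, with kernel of order at most $c$. Elements
outside the kernel are loxodromic, and the limit of their axes contains every arc they fix. They
therefore fix no tripod, and tripod stabilizers have order at most $c$.

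If $\Stab(I)$ is finite, it has order at most $c$. If it is infinite, the kernel is trivial, so
$\Stab(I)$ is abelian and its nontrivial elements are loxodromic. The same then holds for every subarc
$I'$. The elements of $\Stab(I')$ translate the same axes by $o(\mu_j)$, so they fix $I$, and $I$ is
stable. Hence Theorem~\ref{thm:rips} applies, and we may assume that $S$ is a graph of actions. Its
skeleton can be taken minimal \cite[Section~1]{Guirardel}. Consider a nondegenerate vertex tree.

If it is simplicial, $D$ splits over an arc stabilizer. This is finite or lies in some $\E(g)$.

Suppose it is a line with a nonsimplicial action. If the kernel of the vertex action is infinite,
apply \eqref{eq:normalizer} to it. Otherwise the kernel is trivial, and we apply \eqref{eq:normalizer}
to the translations. Either way the vertex group lies in some $\E(g)$, and an incident edge of the
skeleton gives (a). If there is no such edge, then $D\leq\E(g)$. In that case $D$ maps onto $\Z$ or the
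infinite dihedral group, and splits over the kernel.

In the remaining case the kernel fixes a tripod, so it is trivial, and the vertex group is a
hyperbolic $2$-orbifold group. As the orbifold carries an arational foliation, it contains an essential
simple closed $1$-suborbifold. Cutting along it splits the vertex group relative to its point
stabilizers, and so splits $D$. The edge group is virtually cyclic. By arationality it contains an
element $g$ that is hyperbolic on $S$, hence loxodromic. It lies in $\E(g)$ by \eqref{eq:normalizer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We first find a nonempty invariant set $\tau_0$ satisfying (i) and (ii). If $\Delta$ fixes a vertex of
$\wh T$, we take that vertex. Assume it does not.

\step1 Let $\Delta_i$ be the image of $\Delta$ in $G_i$. Choose a descending sequence $(U_j)$ that is
cofinal among the finite index normal subgroups of $U$ containing $W_i$. Then
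$G_i=\varprojlim_j\wh{Q(U_j)}$. So Lemma~\ref{lem:level} provides an approximating sequence for
$\Delta_i$, with $\kappa=1$ and $c=|J_i|$. Call a subgroup of $\Delta_i$ \emph{bounded} if it has finite
image in every $\wh{Q(U_j)}$. We record two facts about a subgroup $H\leq\Delta$.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item If the image of $H$ in $\Delta_i$ is elementary for infinitely many $i$, then $H$ is abelian.
\item If the image of $H$ in $\Delta_i$ is bounded for infinitely many $i$, then $H$ fixes a vertex of
$\wh T$.
\end{enumerate}
For (A), $\Delta$ is torsion-free, so a given element maps to an involution for only finitely many $i$.
For (B), Theorem~\ref{thm:ribes}(ii) shows that $H$ fixes a vertex of each $U_j\backslash T$. As $i$ and
$j$ vary, the groups $U_j$ are cofinal in $U$, and compactness gives a fixed vertex of $\wh T$. In
particular, $\Delta_i$ itself is neither elementary nor bounded for large $i$. We discard the other
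indices.

\step2 The finite subgroups of $\Delta_i$ have bounded order. By Linnell's accessibility theorem
\cite{Linnell}, $\Delta_i$ acts on a tree $S$ with finite edge stabilizers, whose vertex stabilizers are
finitely generated and do not split over finite groups. There are two cases. In each we partition the
edges of a tree into subtrees, called cylinders as in \cite{GL}.

\emph{Case 1: some vertex stabilizer $D$ is not bounded.} Apply Lemma~\ref{lem:limit} to $D$.
Alternative (b) would split $D$ over a finite group. So $D$ splits over an infinite subgroup of some
$\E(g)\leq\Delta_i$. Finite groups are elliptic in this splitting, so it extends to a splitting of
$\Delta_i$ over the same subgroup. Replace $S$ by the Bass--Serre tree of this one edge splitting.

Each edge stabilizer lies in a unique conjugate of $\E(g)$. A cylinder consists of the edges belonging
to one conjugate. Two edges of a cylinder are fixed by commuting elements of infinite order of that
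conjugate. The fixed trees of these elements meet, so one of the two fixes each intermediate edge.
Hence cylinders are connected. Their stabilizers are the conjugates of $\E(g)$.

\emph{Case 2: all vertex stabilizers are bounded.} An edge with trivial stabilizer is a cylinder by
itself. The other edges are grouped according to the maximal finite subgroup that contains their
stabilizer. That subgroup fixes a vertex, and each edge of the cylinder is joined to this vertex
within the cylinder. So cylinders are connected. Their stabilizers are trivial or maximal finite
subgroups.

In both cases, let $R_i$ be the bipartite tree that joins each cylinder to the vertices of $S$ lying on
it. The stabilizers of two distinct cylinders have at most two elements in common. So segments of
length three in $R_i$ have stabilizers of order at most two. By Step~1, $\Delta_i$ fixes no point of
$R_i$. In Case~1 the edge stabilizers of $R_i$ are elementary, and in Case~2 its vertex stabilizers are
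bounded.

\step3 The trees $R_i$ form an approximating sequence for $\Delta$, with $\kappa=3$ and $c=2$. Finite
and elementary subgroups of $\Delta$ are abelian, so Lemma~\ref{lem:nosplit} excludes alternative (a) of
Lemma~\ref{lem:limit}. Let $R$ be the minimal subtree of the tree in (b). By Lemma~\ref{lem:nosplit},
its edge stabilizers are nonabelian. By (A), Case~2 holds for almost all $i$. By (B), every finitely
generated subgroup of a vertex stabilizer of $R$ fixes a vertex of $\wh T$. By compactness, so does the
whole stabilizer.

There is therefore a $\Delta$-equivariant map from the vertices of $R$ to those of $\wh T$. Let $\tau_0$
be its image. The images of adjacent vertices are fixed by a common nontrivial element, so they are
equal or adjacent by Lemma~\ref{lem:acyl}. Thus $\tau_0$ satisfies (i) and (ii).

\step4 Let $\tau$ be the set of vertices that have nontrivial stabilizer in $\Delta$ and are joined to
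$\tau_0$ by a finite edge path. An element of $\Delta$ fixing such a vertex fixes the shortest path from
it to $\tau_0$. So $\tau$ satisfies (i) and (ii), and it spans an ordinary tree.

Let $\sigma$ be a subtree of $\wh T$ invariant under $1\neq\delta\in\Delta$. We apply
Theorem~\ref{thm:ribes}(iii) to $\cl{\langle\delta\rangle}$. Suppose $\delta$ fixes $x\in\tau$. Then all
minimal invariant subtrees are vertices, so $\delta$ fixes a vertex of $\sigma$. That vertex is equal or
adjacent to $x$, and so lies in $\tau$. Otherwise $\delta$ has an axis $\alpha$ with vertices in $\tau$.
Every orbit in $\cl\alpha$ meets $\alpha$, so an invariant subtree of $\cl\alpha$ contains a segment
$[x,\delta x]\subset\alpha$ and equals $\cl\alpha$. Hence $\cl\alpha$ is the unique minimal invariant
subtree, and $\alpha\subset\sigma$. This proves (iii).
\end{proof}

\section{Cubical realization}\label{sec:realization}
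Let $A$ be a right-angled Artin group with finite standard generating set $\V$. For $I\subseteq\V$, let
$\wh A_I$ be the closed subgroup of $\wh A$ generated by $I$. Let $r_I:\wh A\to\wh A_I$ be the retraction
killing the other generators. These retractions commute, and $\wh A_I\cap\wh A_{I'}=\wh A_{I\cap I'}$.

For $v\in\V$, a \emph{$v$-block} is a left coset of $\wh A_{\V\setminus v}$. Let $\lk v$ be the set of
other generators commuting with $v$. The HNN splitting of $A$ with stable letter $v$ is efficient. Its
profinite tree $\TT_v$ has the $v$-blocks as vertices, and the edge $z\wh A_{\lk v}$ joins the blocks of
$z$ and $zv$. For $u\neq v$, the \emph{shadow} of a $u$-block $C$ in $\TT_v$ consists of the $v$-blocks
meeting $C$ and the edges $z\wh A_{\lk v}$ with $z\in C$. It is a translate of the closure of a connected
graph, and hence a subtree.

\begin{lemma}\label{lem:cosets}
Finitely many pairwise intersecting cosets $x_j\wh A_{I_j}$ have a common point.
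\end{lemma}
\begin{proof}
A nonempty intersection of two such cosets is another, so it suffices to treat three. We may assume
$x_1=x_2=1$. Choose points $a_1\in\wh A_{I_1}$ and $a_2\in\wh A_{I_2}$ of the third coset. Applying
$r_{I_1}$ to $a_1^{-1}a_2\in\wh A_{I_3}$ gives $a_1^{-1}r_{I_1}(a_2)\in\wh A_{I_3}$. So $r_{I_1}(a_2)$
lies in all three cosets.
\end{proof}

Let $\Pi_v$ be the subgroup generated abstractly by $v$ and $\wh A_{\V\setminus v}$. It consists of the
elements whose $v$-block is joined to that of $1$ by a finite edge path. Each $r_I$ maps $\Pi_v$ into
itself.

\begin{lemma}\label{lem:finite}
$\bigcap_{v\in\V}\Pi_v=A$.
\end{lemma}
\begin{proof}
Clearly $A$ lies in the intersection. For the converse we use induction on $|\V|$. Let $y$ lie in the
intersection, and fix $v\in\V$. Let $C_0,\ldots,C_d$ be the reduced path in $\TT_v$ from the block of
$1$ to the block of $y$. We use a second induction on $d$. If $d=0$, then $y=r_{\V\setminus v}(y)$, and
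the first induction applies.

Let $d>0$. The first edge joins the blocks of $g$ and $gv^\epsilon$, for some $g\in\wh A_{\V\setminus v}$
and $\epsilon=\pm1$. The element $g$ is determined up to right multiplication by $\wh A_{\lk v}$, so we
may assume $r_{\lk v}(g)=1$. We claim that $g\in\Pi_u$ for every $u\neq v$.

The shadows of $C_j$ and $C_{j+1}$ in $\TT_u$ meet, because $z$ and $zv$ always lie in the same
$u$-block. So the union of the shadows of $C_0,\ldots,C_d$ is a subtree. It contains the finite path
from the $u$-block of $1$ to that of $y$. Let $C$ be the last vertex of this path in the shadow of
$C_0$. Then $C\subset\Pi_u$. Also $C$ lies in the shadow of some $C_j$ with $j\geq1$, since either
$y\in C$ or the next edge of the path lies in such a shadow.

The shadow of $C$ in $\TT_v$ now contains $C_0$ and $C_j$, and hence the edge from $C_0$ to $C_1$. Since
$Cv=C$, this means that $C$ contains an element $z=gl$ with $l\in\wh A_{\lk v}$. Then $z\in\Pi_u$ and
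$l=r_{\lk v}(z)\in\Pi_u$, which proves the claim.

By the case $d=0$, we have $g\in A$. The second induction applies to $(gv^\epsilon)^{-1}y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Use $\Phi$ to regard $\Delta$ as a discrete form of $\wh\Gamma$. We must conjugate it into $\Gamma$.

\step1 Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex $X$. By \cite{Agol}, there is a
torsion-free normal subgroup $U$ of finite index such that $U\backslash X$ is special. Hyperplane
stabilizers are quasiconvex and separable, so each is malnormal in a finite index subgroup
\cite[Theorem~9.3]{HrW}. After shrinking $U$, we may assume that they are all malnormal in $U$, and that
$U$ is an orientable Poincar\'e duality group. Put $D=\Delta\cap\wh U$.

Let $\V$ be the set of hyperplanes of $U\backslash X$. For $v\in\V$, let $T_v$ be the tree dual to the
lifts of $v$. Then $(U,T_v)$ is admissible with one orbit of edges. Let $A$ be the right-angled Artin
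group on $\V$ in which crossing hyperplanes commute. By \cite{HW}, $U$ is a retract of a finite index
subgroup $A'\leq A$. Moreover, there is a $U$-equivariant map $X^0\to A$ under which crossing a lift of
$v$ is right multiplication by $v^{\pm1}$. It induces $\wh U$-equivariant maps of profinite graphs
$\wh T_v\to\TT_v$. Let $\tau_v\subset\wh T_v$ be given by Theorem~\ref{thm:tree} for $D$, and let
$\tau'_v$ be its image, a set of $v$-blocks.

\step2 For $u\neq v$, we claim that each block in $\tau'_u$ meets a block in $\tau'_v$. Let
$x\in\tau_u$, and write $x=gx_0$ with $g\in\wh U$ and $x_0\in T_u$. The vertices of $X$ over $x_0$ span a
connected subcomplex. Its image $\sigma_0$ in $T_v$ is a tree invariant under $\Stab_U(x_0)$. So
$\sigma=g\cl{\sigma_0}$ is a subtree of $\wh T_v$ invariant under $\Stab_{\wh U}(x)$. By compactness, the
block of every vertex of $\sigma$ meets the block of $x$. By Theorem~\ref{thm:tree}(ii) and (iii),
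$\sigma$ meets $\tau_v$. This proves the claim.

\step3 We choose pairwise intersecting blocks $C_v\in\tau'_v$, one at a time. Suppose some have been
chosen, and let $v$ be a new generator. The shadows in $\TT_v$ of the chosen blocks intersect pairwise,
and each meets $\tau'_v$ by Step~2. By Theorem~\ref{thm:tree}(i), some finite subtree with vertices in
$\tau'_v$ meets them all. Lemma~\ref{lem:helly} gives a vertex $C_v\in\tau'_v$ lying in all these
shadows.

By Lemma~\ref{lem:cosets}, the blocks $C_v$ have a common point $z$. For $\delta\in D$, the $v$-blocks of
$z$ and $\delta z$ both belong to $\tau'_v$. So $z^{-1}\delta z\in\Pi_v$ for every $v$, and
Lemma~\ref{lem:finite} gives $z^{-1}Dz\leq A$.

\step4 Since $\wh A=\wh{A'}A$, we may assume $z\in\wh{A'}$. Then $z^{-1}Dz\leq A\cap\wh{A'}=A'$. Apply
the completed retraction $\wh{A'}\to\wh U$, which fixes $D$ pointwise. If $u$ is the image of $z$, we
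obtain $u^{-1}Du\leq U$.

The group $u^{-1}Du$ is dense in $\wh U$, so it is not virtually cyclic. Every element of
$u^{-1}\Delta u$ normalizes it, and therefore lies in $\Gamma$ by Lemma~\ref{lem:conjugator}. Set
$f(\delta)=u^{-1}\delta u$. Then $\Phi=\Inn(u)\circ\wh f$ by continuity. If $u'$ also conjugates $\Delta$
into $\Gamma$, the same lemma gives $u^{-1}u'\in\Gamma$, which proves uniqueness.
\end{proof}

\section{Lattice rigidity}\label{sec:lattices}
A dense subgroup of finite index in $\Gamma$ is all of $\Gamma$. So in each case it is enough to show
that the image of $f$ has finite index.

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
By Theorem~\ref{thm:realization}, we may regard $\Delta$ as a Grothendieck subgroup of $\Gamma$. Let
$U\leq\Gamma$ be torsion-free, orientation preserving and of finite index, and put $D=\Delta\cap U$. A
subgroup of infinite index in $U$ is the fundamental group of a noncompact aspherical $n$-manifold, so
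it has cohomological dimension less than $n$. Hence $\Delta=\Gamma$ if $\Delta$ has virtual
cohomological dimension at least $n$.

This condition holds if $\Delta$ is good, because then
$H^n(D,\F_p)\cong H^n(\wh U,\F_p)\cong H^n(U,\F_p)\neq0$. It also holds if $\Delta$ is isomorphic to a
lattice in $\Isom(\HH^n)$. Indeed, $\Delta\leq\Gamma$ contains no $\Z^2$, so that lattice is cocompact.
If $n=3$, all finitely generated subgroups of $\Gamma$ are separable \cite{Agol}, so the dense subgroup
$\Delta$ is $\Gamma$.

For an automorphism of $\wh\Gamma$, the embedding $f:\Gamma\to\Gamma$ is onto by the dimension argument.
So $\Out(\Gamma)\to\Out(\wh\Gamma)$ is surjective. It is injective by the uniqueness of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
By Theorem~\ref{thm:lattices}, it suffices to consider a finitely presented Grothendieck subgroup
$\Delta\leq\Gamma$. Let $\mathcal H$ be the set of geodesic hyperplanes of $\HH^4$ on which their
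stabilizers in $\Gamma$ act cocompactly. As $\Gamma$ is of simplest type, $\mathcal H$ is dense in the
space of hyperplanes. Each $h\in\mathcal H$ projects to an embedded two-sided hypersurface in some
orientable finite cover $U\backslash\HH^4$ with $U$ special \cite{BHW}. Let $T$ be the tree dual to
$Uh$, and put $W=\Stab_U(h)$ and $D=\Delta\cap U$.

\step1 Suppose $h$ crosses the axis of an element $\delta\in\Delta$ transversely. We show that
$\Delta\cap W$ has finite index in $W$. We may shrink $U$ and replace $\delta$ by a power lying in $D$.
The $U$-translates of $h$ crossing the axis form finitely many $\langle\delta\rangle$-orbits. Since
$\langle\delta\rangle W$ is separable, we can shrink $U$ once more so that they all lie in the orbit of
$h$. They are then all crossed in the same direction. Again replace $\delta$ by a power in $D$.

Since $D$ is finitely presented, it acts cocompactly on a tree $S$ with finitely generated edge
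stabilizers and an equivariant map $S\to T$ taking edges to edges \cite{Dunwoody}. Each orbit of edges
of $S$ defines a homomorphism $D\to\Z$ by signed counting. The sum of these homomorphisms over the
orbits above $Dh$ is nonzero on $\delta$. So one of them, say $\phi$, is nonzero, and it is represented
by an edge with finitely generated stabilizer $H\leq W$. Choose a prime $p$ such that $\phi$ is nonzero
modulo $p$.

The class $\phi\in H^1(D,\F_p)$ lifts to $H^1(D,\F_p[D/H])$. The groups $D$ and $U$ have the same first
cohomology with finite coefficients. So for every finite index subgroup $U'\leq U$ containing $H$, the
corestriction
\[
H^1(U',\F_p)=H^1(U,\F_p[U/U'])\longrightarrow H^1(U,\F_p)
\]
is nonzero. By duality, the restriction $H^3(U,\F_p)\to H^3(U',\F_p)$ is nonzero. As $H^3(U,\F_p)$ is
finite and $U$ is good, the direct limit over $U'$ gives $H^3(\cl H,\F_p)\neq0$.

Now $W$ is a closed hyperbolic $3$-manifold group. Its finitely generated subgroups are separable and
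good \cite{Agol,AFW}. Hence $\cl H=\wh H$ and $H^3(H,\F_p)\neq0$. So $H$ has finite index in $W$.

\step2 The group $\Delta$ has an element of infinite order, and its axis crosses some
$h\in\mathcal H$. If $h'\in\mathcal H$ crosses $h$, then it crosses the axis of an element of
$\Delta\cap\Stab(h)$, because this group acts cocompactly on $h$ by Step~1. Any two members of
$\mathcal H$ are crossed by a third. It follows that every member of $\mathcal H$ crosses an axis of
$\Delta$, and so has its stabilizer virtually contained in $\Delta$.

Fix $h$, $U$ and $T$. Every edge of $T$ now lies on the axis in $T$ of an element of $D$. So $T$ is a
minimal $D$-tree, and $D\backslash T$ is finite because $D$ is finitely generated. Thus $D$ has finitely
many orbits on $U/W$, and it meets each stabilizer in a subgroup of finite index. Therefore
$[U:D]<\infty$, and $\Delta=\Gamma$.
\end{proof}

\begin{thebibliography}{99}\small
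\bibitem{Agol} I. Agol, The virtual Haken conjecture, \emph{Doc. Math.} 18 (2013).
\bibitem{AGM} I. Agol, D. Groves, J. Manning, An alternate proof of Wise's malnormal special quotient theorem, \emph{Forum Math. Pi} 4 (2016).
\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{$3$-manifold groups}, EMS, 2015.
\bibitem{Baumslag} B. Baumslag, Residually free groups, \emph{Proc. London Math. Soc.} 17 (1967).
\bibitem{BHW} N. Bergeron, F. Haglund, D. Wise, Hyperplane sections in arithmetic hyperbolic manifolds, \emph{J. London Math. Soc.} 83 (2011).
\bibitem{BW} N. Bergeron, D. Wise, A boundary criterion for cubulation, \emph{Amer. J. Math.} 134 (2012).
\bibitem{BZ} M. Boggi, P. Zalesskii, Finite subgroups of the profinite completion of good groups, arXiv:2406.08639.
\bibitem{BG} M. Bridson, F. Grunewald, Grothendieck's problems concerning profinite completions and representations of groups, \emph{Ann. of Math.} 160 (2004).
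\bibitem{BMRS20} M. Bridson, D. McReynolds, A. Reid, R. Spitler, Absolute profinite rigidity and hyperbolic geometry, \emph{Ann. of Math.} 192 (2020).
\bibitem{BMRS21} M. Bridson, D. McReynolds, A. Reid, R. Spitler, On the profinite rigidity of triangle groups, \emph{Bull. London Math. Soc.} 53 (2021).
\bibitem{Dunwoody} M. Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985).
\bibitem{Goel} Goel, preprints Hexagon 2612.03296 and 2612.04105 (2026), as cited in arXiv:2612.37872.
\bibitem{Guirardel} V. Guirardel, Actions of finitely generated groups on $\mathbb R$-trees, \emph{Ann. Inst. Fourier} 58 (2008).
\bibitem{GL} V. Guirardel, G. Levitt, Trees of cylinders and canonical splittings, \emph{Geom. Topol.} 15 (2011).
\bibitem{HW} F. Haglund, D. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008).
\bibitem{Hou} Y. Hou, Cubical residual complexes and profinite rigidity of real hyperbolic lattices, arXiv:2609.16020.
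\bibitem{HrW} G. C. Hruska, D. Wise, Packing subgroups in relatively hyperbolic groups, \emph{Geom. Topol.} 13 (2009).
\bibitem{JZ21} A. Jaikin-Zapirain, The universality of Hughes-free division rings, \emph{Selecta Math.} 27 (2021).
\bibitem{JZ23} A. Jaikin-Zapirain, The finite and soluble genus of finitely generated free groups, \emph{Camb. J. Math.} 11 (2023).
\bibitem{JZL} A. Jaikin-Zapirain, A. Lubotzky, Some remarks on Grothendieck pairs, 2024.
\bibitem{KL} W. Kantor, A. Lubotzky, The probability of generating a finite classical group, \emph{Geom. Dedicata} 36 (1990).
\bibitem{KS} D. Kielak, B. Sun, Agrarian and $\ell^2$-Betti numbers of locally indicable groups, with a twist, \emph{Math. Ann.} 390 (2024).
\bibitem{KW} R. Kropholler, G. Wilkes, Profinite properties of RAAGs and special groups, arXiv:1603.07197.
\bibitem{LLM} M. Larsen, A. Lubotzky, C. Marion, Deformation theory and finite simple quotients of triangle groups II, \emph{Groups Geom. Dyn.} 8 (2014).
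\bibitem{Linnell} P. Linnell, On accessibility of groups, \emph{J. Pure Appl. Algebra} 30 (1983).
\bibitem{LLS} P. Linnell, W. L\"uck, T. Schick, The limit of $\F_p$-Betti numbers of a tower of finite covers with amenable fundamental groups, \emph{Proc. Amer. Math. Soc.} 139 (2011).
\bibitem{Liu} Y. Liu, Finite-volume hyperbolic $3$-manifolds are almost determined by finite quotient groups, \emph{Invent. Math.} 231 (2023).
\bibitem{Min06} A. Minasyan, Separable subsets of GFERF negatively curved groups, \emph{J. Algebra} 304 (2006).
\bibitem{Min12} A. Minasyan, Hereditary conjugacy separability of right angled Artin groups and its applications, \emph{Groups Geom. Dyn.} 6 (2012).
\bibitem{NR} G. Niblo, L. Reeves, Coxeter groups act on CAT(0) cube complexes, \emph{J. Group Theory} 6 (2003).
\bibitem{PS} N. Petrosyan, B. Sun, Cohomology of group theoretic Dehn fillings II, \emph{Adv. Math.} 437 (2024).
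\bibitem{Ribes} L. Ribes, \emph{Profinite graphs and groups}, Springer, 2017.
\bibitem{Sela} Z. Sela, Acylindrical accessibility for groups, \emph{Invent. Math.} 129 (1997).
\bibitem{Wilton} H. Wilton, Essential surfaces in graph pairs, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem{WZ17} H. Wilton, P. Zalesskii, Distinguishing geometries using finite quotients, \emph{Geom. Topol.} 21 (2017).
\bibitem{WZ19} H. Wilton, P. Zalesskii, Profinite detection of $3$-manifold decompositions, \emph{Compos. Math.} 155 (2019).
\bibitem{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, 2021.
\bibitem{Xu} X. Xu, Profinite rigidity in lattices of $\PSL(2,\mathbb C)$, arXiv:2608.07350.
\end{thebibliography}

\end{document}
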